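# Fano varieties are simply connected in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth Fano variety over an algebraically closed field of characteristic $p>0$ is simply connected. The same holds for every normal proper variety birational to a log Fano pair with strongly $F$-regular singularities. The main step is to construct a finite purely inseparable cover with positive tangent sheaf. No global Frobenius splitting, liftability, or bound on $p$ is assumed.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and $\pi_1$ is the étale fundamental group.

In characteristic zero, resolving a klt singularity does not change the fundamental group, and resolutions of log Fano varieties are simply connected (Kollár [Ko1], Takayama [Ta]). Biswas and Hogadi [BH] proved the first statement for quotient singularities in every characteristic. The next basic case is the cone over a smooth Fano variety $X$. Locally at the vertex, the statement then says exactly that $\pi_1(X)=1$. To my knowledge, this has been open in characteristic $p$ in every dimension at least four.

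### Previous results

* Smooth Fano varieties are rationally chain connected [Ca, KMM]. Their fundamental group is therefore finite, of order prime to $p$ (see [CL]). Chain connectedness cannot give triviality, since there are unirational surfaces with $\pi_1=\mathbb Z/5$ [Shi].
* Kollár proved that smooth projective separably rationally connected varieties are simply connected (see [De]). He also asked whether all smooth Fano varieties are separably rationally connected. Waldron and Witaszek [WW] recently found a counterexample of dimension four.
* Smooth Fano varieties are known to be simply connected in dimension at most three [SB], and when they are Frobenius split (see [LL, Theorem 1.3]). Both cases follow from $\chi(\mathcal O_X)=1$.
* Jovinelly, Lehmann and Riedl [JLR2] proved that a *globally* $F$-regular projective variety has a purely inseparable cover containing very free curves, and is rationally chain connected. Their proof uses a global Frobenius splitting. Smooth Fano varieties need not have one, as the example of [WW] shows.

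### New results

We call $(X,\Delta)$ a *strongly $F$-regular log Fano pair* if:

* $X$ is a normal projective variety, $\Delta\ge0$ is a $\mathbb Q$-divisor, and $-(K_X+\Delta)$ is an ample $\mathbb Q$-Cartier divisor;
* for every effective Cartier divisor $N$ and all sufficiently divisible $e$, the map $\mathcal O_X\to F^e_*\mathcal O_X(\lceil (p^e-1)\Delta\rceil+N)$ splits *locally* on $X$.

The second condition is the usual local notion of strong $F$-regularity [SS, §3]. It holds automatically when $X$ is smooth and $\Delta=0$. For suitable $\Delta$, the class includes smooth projective varieties with $-K_X$ nef and big, Fano varieties with tame quotient singularities, and globally $F$-regular projective varieties [SS].

**Theorem A.** *Every smooth Fano variety over $k$ is simply connected. More generally, let $(X,\Delta)$ be a strongly $F$-regular log Fano pair. Then:*

1. *$\pi_1(Z)=1$ for every normal proper variety $Z$ birational to $X$;*
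2. *$\pi_1(X_{\rm reg})$ is finite;*
3. *$X$ is rationally chain connected.*

A morphism $f:C\to U$ from a smooth connected projective curve to a smooth variety is *very free* if $f^*T_U$ is ample. The genus of $C$ is arbitrary.

**Theorem B.** *Let $(X,\Delta)$ be a strongly $F$-regular log Fano pair of positive dimension, and let $H$ be ample. There is a finite purely inseparable cover $\pi:Y\to X$, with $Y$ normal, such that:*

1. *all strong Harder–Narasimhan slopes of $T_Y$ with respect to $\pi^*H$ are positive;*
2. *the smooth locus of $Y$ contains a very free curve.*

The cover cannot be omitted, because the fourfold of [WW] has an ample line bundle inside $\Omega_X$. Thus Kollár's question has a positive answer once one allows a universal homeomorphism and curves of positive genus. I do not prove that the curve can be chosen rational.

**Corollary C.** *Let $X$ be a smooth Fano variety over $k$.*

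1. *For every ample line bundle $L$, the resolution $\operatorname{Tot}(L^{-1})\to\operatorname{Spec}\bigoplus_{m\ge0}H^0(X,L^m)$ induces an isomorphism on $\pi_1$.*
2. *Every automorphism of $X$ of prime order has a fixed point.*
3. *$\operatorname{Pic}(X)$ has no torsion of order prime to $p$, and every stratified bundle on $X$ is trivial.*

### Method

We define the *cost* of a purely inseparable cover as the largest loss of slope under push-forward. Section 3 proves a dichotomy for an arbitrary normal projective variety. Either some purely inseparable cover has positive tangent sheaf, or there are covers of very small cost carrying divisors of very small degree. Section 4 excludes the second alternative for Fano varieties. Sections 5 and 6 produce very free curves and degenerate them.

Covers defined by foliations come from Ekedahl [Ek] and were used for related purposes in [She] and [JLR2]. The rank estimate in Section 3 is modelled on the algebraicity arguments of Bost [Bo] and Bogomolov–McQuillan [BM].

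## 2. Slopes on purely inseparable models

In Sections 2–4, $X$ is a normal projective variety of dimension $n\geq1$ and $H$ is very ample. Put $h=H^n$ and $K=k(X)$. The letters $q,q_0,q_1$ denote powers of $p$, and $F$ is the absolute Frobenius.

### Models and degrees

A *model* is a field $E$ with $K^q\subset E\subset K^{1/q}$ for some $q$. It defines a normal projective variety $X_E$, with the topological space of $X$ and structure sheaf $\mathcal O_X^{1/p^\infty}\cap E$. An inclusion $E\subset E'$ gives a finite universal homeomorphism $X_{E'}\to X_E$.

An open set is *big* if its complement has codimension at least two. A *bundle on $E$* is a vector bundle on a big open subset of $X_E$, and we shrink big open sets freely. We may thus treat the $X_E$ as smooth, the maps between them as flat, and saturated subsheaves as subbundles. Write $T_E$ and $\Omega_E$ for the tangent and cotangent bundles.

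Let $H_E$ be the $\mathbb Q$-Cartier class induced by $H$. Put
$$\deg V=\frac{c_1(V)\cdot H_E^{n-1}}{[E:K]},\qquad\text{where } [E:K]:=\frac{[E:K^q]}{[K:K^q]}.$$
This degree is invariant under pull-back to a larger model. The $q$-th power map gives an isomorphism of schemes between $X_E$ and $X_{E^q}$. *Transporting* a bundle from $E$ to $E^q$ along it multiplies its degree by $q$.

### Slopes

We use two theorems [La, Theorems 2.7 and 6.1]:

* the Harder–Narasimhan factors of $F^{e*}V$ are strongly semistable for $e\gg0$;
* tensor products of strongly semistable sheaves are strongly semistable.

They are stated there for smooth projective varieties with nef polarizations. The normal case follows by taking a generically étale alteration, since Harder–Narasimhan filtrations commute with finite separable pull-back.

Consequently, the Harder–Narasimhan filtration of $V$ stabilizes after pull-back to a sufficiently large model. We call the result the *slope filtration*. Its slopes, repeated according to rank, form a vector
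$$s(V)=(s_1(V)\ge\dots\ge s_{\operatorname{rk}V}(V)).$$
These are the *slopes of $V$*. Write $\mu^+(V)$ for the largest and $\mu^-(V)$ for the smallest. The following properties are standard consequences.

* **(S1)** Dualizing negates slopes, and $F^*$ multiplies them by $p$. The slopes of $V\otimes W$ are the sums $s_i(V)+s_j(W)$.
* **(S2)** A nonzero map $V\to W$ forces $\mu^-(V)\le\mu^+(W)$. If it is generically surjective, then $\mu^-(V)\le\mu^-(W)$. If it is injective, then $s_i(V)\le s_i(W)$ for $i\le\operatorname{rk}V$.
* **(S3)** Suppose $V$ is filtered by subbundles. Every subsheaf of rank $w$ has degree at most the sum of the $w$ largest slopes of $\operatorname{gr}V$. Hence $s(V)$ is *majorized* by $s(\operatorname{gr}V)$: it lies in the convex hull of the permutations of that vector.

### Cost

For models $E\subset E'$, with induced map $\pi$, define the *cost* $\kappa(E'/E)\in[0,\infty]$ to be the least $\kappa\geq 0$ such that
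$$\mu^-(\pi_*V)\ge\mu^-(V)-\kappa$$
for all nonzero bundles $V$ on $E'$. Directly from the definition,
$$\kappa(E''/E)\le\kappa(E''/E')+\kappa(E'/E),\qquad \kappa(E'^q/E^q)=q\,\kappa(E'/E).\tag{1}$$

A *foliation* is a subbundle $\mathcal F\subset T_E$ closed under brackets and $p$-th powers. Taking constants, $\mathcal F\mapsto E^{\mathcal F}$, identifies foliations with the fields between $E^p$ and $E$. At each closed point of a big open set there are formal coordinates in which $\mathcal F=\langle\partial_1,\dots,\partial_r\rangle$. The quotient then has coordinates $x_1^p,\dots,x_r^p,x_{r+1},\dots,x_n$ [Ek].

**Lemma 2.1.** *Let $E\subset E'\subset E^{1/p}$, and let $\Omega=\Omega_{E'/E}$ have rank $r$. For every bundle $V$ on $E'$, the bundle $\pi^*\pi_*V$ has a filtration with quotients $V\otimes A_l$ for $0\le l\le r(p-1)$. Here $A_0=\mathcal O$, $\sum_l\operatorname{rk}A_l=p^r$, and for $l>0$ the slopes of $A_l$ lie in $[l\mu^-(\Omega),\,l\mu^+(\Omega)]$.*

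*Proof.* The scheme $X_{E'}\times_{X_E}X_{E'}$ has local form $\mathcal O[\epsilon_1,\dots,\epsilon_r]/(\epsilon_1^p,\dots,\epsilon_r^p)$. Filter $\pi^*\pi_*V=\mathrm{pr}_{1*}\mathrm{pr}_2^*V$ by the powers of the ideal of the diagonal. The quotients are $V\otimes A_l$, where $A_l$ is the degree $l$ part of $\operatorname{Sym}\Omega$ modulo $p$-th powers of linear forms. (For the Frobenius map, this is the filtration of [Su].)

The bundle $A_l$ is a quotient of $\Omega^{\otimes l}$. Symmetrization also embeds it in $\Omega^{\otimes l}$, because $a!$ is invertible for $a<p$. Now apply (S1) and (S2). ∎

For a foliation $\mathcal F$, put $E[\mathcal F]=(E^{\mathcal F})^{1/p}$. Then $E\subset E[\mathcal F]\subset E^{1/p}$.

**Lemma 2.2.** *Let $\mathcal F\subsetneq T_E$ be a foliation, $Q=T_E/\mathcal F$, and $E'=E[\mathcal F]$. There is an exact sequence*
$$0\to Q'\to T_{E'}\to\pi^*\mathcal F\to0\qquad\text{with}\quad s(Q')=s(Q)/p.$$
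*Moreover, $\kappa(E'/E)\le n\max(0,\mu^+(Q))$.*

*Proof.* In the coordinates above, $X_{E'}$ has coordinates $x_1,\dots,x_r,x_{r+1}^{1/p},\dots,x_n^{1/p}$. So $d\pi$ has image $\pi^*\mathcal F$ and kernel $Q'=\Omega_{E'/E}^\vee$. The rule $F^*(dy)\mapsto d(y^p)$, with the last differential taken on $X_E$, gives an isomorphism $F^*\Omega_{E'/E}\cong\pi^*Q^\vee$. This proves the first assertion.

The bound on the cost follows from Lemma 2.1 and (S3), since $l\le n(p-1)$ and $\mu^-(\Omega_{E'/E})=-\mu^+(Q)/p$. ∎

The slope filtration of $T_E$ need not be defined over $E$. When it is not, we still obtain a foliation. The same device appears in [JLR2, §3.2].

**Lemma 2.3.** *Let $P$ be a nonzero proper step of the slope filtration of $T_E$, with quotient $Q$. Put $g=\mu^-(P)-\mu^+(Q)>0$. If $P$ is not defined over $E$, there is a foliation $\mathcal F\subsetneq T_E$ with $\mu^+(T_E/\mathcal F)\le-pg$.*

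*Proof.* In a suitably ordered $E$-basis of the generic fibre of $T_E$, write $P$ as the graph of a matrix $(u_{ij})$. Let $q=p^e$ be minimal such that all $v_{ij}:=u_{ij}^q$ lie in $E$. Then $q\ge p$, and some $v_{ij}$ is not in $E^p$.

Transport from $E^{1/q}$ to $E$ turns $P$ into a subbundle $P_1\subset F^{e*}T_E$, with quotient $Q_1$. It is the graph of $(v_{ij})$ in a basis that is horizontal for the canonical connection. Its second fundamental form is a linear map
$$P_1\otimes Q_1^\vee\to\Omega_E$$
whose image is generically spanned by the $dv_{ij}$. Let $N\ne0$ be the saturation of this image. By (S1) and (S2), $\mu^-(N)\ge qg\ge pg$.

The annihilator $\mathcal F$ of $N$ consists of the derivations killing every $v_{ij}$. It is therefore a foliation, and $T_E/\mathcal F=N^\vee$. ∎

## 3. A dichotomy

No positivity is assumed in this section. We first show that negative slopes can be made arbitrarily small at no cost.

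**Lemma 3.1.** *There are models $E_j\supset K$ with $\kappa(E_j/K)=0$ such that $s(T_{E_j})$ converges to a vector with nonnegative entries.*

*Proof.* Suppose that $\mu^-(T_E)=-\lambda<0$. We claim that there is a foliation $\mathcal F\subsetneq T_E$ with
$$\mu^+(T_E/\mathcal F)\le-\lambda p^{1-n}.\tag{2}$$

At most $n-1$ slopes exceed $-\lambda$. So one of the $n$ disjoint intervals $(-\lambda p^{-i},-\lambda p^{-i-1}]$, $0\le i<n$, contains no slope. Write it as $(-a,-a/p]$, where $a\ge\lambda p^{1-n}$. Let $P$ be the step of the slope filtration with slopes $>-a/p$. Its quotient $Q$ is nonzero and has $\mu^+(Q)\le-a$. There are three cases.

* If $P=0$, take $\mathcal F=0$.
* If $P\ne0$ is defined over $E$, then all slopes of $P\otimes P$ and of $F^*P$ exceed $-a$. The bracket map $P\otimes P\to Q$ vanishes by (S2). The $p$-th power map $F^*P\to Q$ is then linear and vanishes for the same reason. Take $\mathcal F=P$.
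* If $P$ is not defined over $E$, apply Lemma 2.3, noting that $pg>p(a-a/p)\ge a$.

This proves (2). Put $E'=E[\mathcal F]$, and let $d^+(V)$ denote the sum of the positive slopes of $V$. Lemma 2.2, (S2) and (S3) give
$$\kappa(E'/E)=0,\qquad d^+(T_{E'})\le d^+(\mathcal F)\le d^+(T_E),\qquad \deg T_{E'}\ge\deg T_E+\tfrac12\lambda p^{1-n}.$$

Iterate this construction, starting from $K$. If it reaches a model with $\mu^-(T_E)\ge0$, take a constant sequence. Otherwise we get models $E_j$ with $\mu^-(T_{E_j})=-\lambda_j<0$. Since
$$\deg T_{E_j}\le d^+(T_{E_j})\le d^+(T_K),$$
the series $\sum\lambda_j$ converges. Thus $\lambda_j\to0$, and the vectors $s(T_{E_j})$ are bounded. Pass to a convergent subsequence. ∎

**Proposition 3.2.** *At least one of the following holds.*

* **(a)** *There is a model $E\supset K$ with $\mu^-(T_E)>0$.*
* **(b)** *There is an integer $b$ such that, for every $q$, there are a model $D\supset K^q$ and an effective divisor $G$ on $X_D$ with*
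$$\kappa(D/K^q)\le\tfrac12,\qquad 1\le\deg G\le b.$$

*Proof.* Assume that (a) fails.

**Step 1: an extremal limit.** Call a sequence of models $E_j\supset K$ *admissible with limit $\sigma$* if $\kappa(E_j/K)\to0$ and $s(T_{E_j})\to\sigma$. Let $\mathcal S\subset\mathbb R^n$ be the set of such limits with nonnegative entries. It is nonempty by Lemma 3.1 and closed by a diagonal argument.

Choose $\sigma\in\mathcal S$ of least Euclidean norm. Let $r$ be the number of its positive entries. Since (a) fails, $r<n$.

**Step 2: the limit is stable under a further cover.** Let $(E_j)$ be any admissible sequence with limit $\sigma$. For $j\gg0$, the slope filtration of $T_{E_j}$ has a step $P_j$ of rank $r$, with quotient $Q_j$. If $r=0$, this means $P_j=0$.

For $j\gg0$, the step $P_j$ is defined over $E_j$. Indeed, if $r>0$, the gap tends to $\sigma_r>0$, whereas $\mu^-(T_{E_j})\to0$. So the quotient furnished by Lemma 2.3 cannot exist. Also $\mu^-(P_j)>\max(0,\mu^+(Q_j))$ for large $j$. Hence the bracket and $p$-th power maps to $Q_j$ vanish, and $P_j$ is a foliation.

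Put $E_j'=E_j[P_j]$. We claim that $(E'_j)$ is again admissible with limit $\sigma$.

Since $s(Q_j)\to0$, Lemma 2.2 and (1) give $\kappa(E_j'/K)\to0$. By Lemma 2.2 and (S3), the vector $s(T_{E_j'})$ is majorized by $(s(P_j),s(Q_j)/p)$, which tends to $\sigma$. So these vectors are bounded, and every accumulation point $\sigma'$ is majorized by $\sigma$. In particular $\sigma'$ has nonnegative entries, so $\sigma'\in\mathcal S$.

By strict convexity, $\|\sigma'\|<\|\sigma\|$ unless $\sigma'$ is a permutation of $\sigma$. Both vectors are decreasing, so minimality gives $\sigma'=\sigma$. This proves the claim.

**Step 3: a tower.** Put $\gamma=\sigma_r/2$ if $r>0$, and $\gamma=1$ if $r=0$. Put $\beta=\max(1,2ph/\gamma)$. Since $r<n$, we can fix $m\geq1$ with
$$h^0(X,mH)>2(\beta m)^r.\tag{3}$$
These choices do not depend on $q$.

Now let $q=p^e$. Apply Step 2 repeatedly, and then take $j$ large. This gives models
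$$K\subset E^{(0)}\subset E^{(1)}\subset\dots\subset E^{(e)},\qquad E^{(i+1)}=E^{(i)}[P^{(i)}],$$
where each $P^{(i)}$ is a foliation of rank $r$ with all slopes at least $\gamma$, and $\kappa(E^{(e)}/K)\le1/(2q)$.

Set $D_i=(E^{(i)})^{p^i}$ and $D=D_e$. Then
$$D_0\supset D_1\supset\dots\supset D_e=D\supset K^q,$$
and $\kappa(D/K^q)\le\frac12$ by (1). Each step satisfies $D_i^p\subset D_{i+1}$. The bundle $\Omega_{D_i/D_{i+1}}$ is the transport of $(P^{(i)})^\vee$. So it has rank $r$, and its slopes are at most $-p^i\gamma$.

**Step 4: a rank bound.** Let $L$ be the pull-back of $\mathcal O_X(mH)$ to $D_0$, and let $\rho:X_{D_0}\to X_D$ be the natural map. Apply Lemma 2.1 to each step of the tower. We obtain a filtration of $\rho^*\rho_*L$ with quotients
$$L\otimes A_{0,l_0}\otimes\dots\otimes A_{e-1,l_{e-1}}.$$
The slopes of such a quotient are at most $mh-\gamma\sum_i l_ip^i$.

Let $i_0\ge0$ be minimal with $\gamma p^{i_0}\ge2mh$. Then $p^{i_0}\le\beta m$. If $l_i>0$ for some $i\ge i_0$, the quotient has slopes at most $-mh$. The remaining quotients have slopes at most $mh$, and their total rank $R$ satisfies
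$$R\le p^{ri_0}\le(\beta m)^r.$$
By (S3), a subsheaf of $\rho_*L$ of rank $w>2R$ has degree at most $Rmh-(w-R)mh<0$.

Let $W$ be the image of the evaluation map
$$H^0(X,mH)\otimes_k\mathcal O_{X_D}\to\rho_*L.$$
It is globally generated, so $\deg W\ge0$. Therefore $\operatorname{rk}W\le2R<h^0(X,mH)$ by (3). Also $\deg W\le mh\cdot h^0(X,mH)$ by (S3).

**Step 5: the divisor.** Choose an effective divisor $G_0$ with $\mathcal O(G_0)\cong\det W$. Suppose that $G_0=0$. The Plücker coordinates of the quotient $W$ are then regular functions on a big open subset of $X_D$, so they are constant. The kernel of the evaluation map is thus generated by a subspace of $H^0(X,mH)$, which is nonzero by the rank bound. This is impossible, because a nonzero section of $mH$ gives a nonzero section of $\rho_*L$.

Hence $0<\deg G_0\le mh\cdot h^0(X,mH)$. Let $G$ be the smallest positive multiple of $G_0$ of degree at least $1$. Then (b) holds with $b=2+mh\cdot h^0(X,mH)$. ∎

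## 4. Fano varieties satisfy the first alternative

For a sheaf $M$ on $X$ and $q=p^e$, write $M^{1/q}=F^e_*M$. It is the transport of $M$ to $K^{1/q}$, viewed as an $\mathcal O_X$-module.

### A filtration on sections

Let $L$ be a line bundle on $X$, and let $a\in\mathbb R$. Define $\Phi^a_q(L)\subset H^0(X,L)$ as follows. A section $s$ belongs to it if there are

* a bundle $V$ on $K^q$ with all slopes at least $a$, and
* an $\mathcal O_X^q$-linear map $V\to L$ on a big open set,

such that $s$ lies in the image of the generic fibre of $V$.

Taking direct sums shows that $\Phi_q^a(L)$ is a $k$-subspace. Pulling $V$ back from $K^{pq}$ to $K^q$ shows that $\Phi^a_{pq}(L)\subset\Phi^a_q(L)$. Put
$$\Phi^a(L)=\bigcap_q\Phi_q^a(L).$$
This filtration is decreasing in $a$ and has three properties.

* **(F1)** $\Phi^0(L)=H^0(X,L)$, and $\Phi^a(L)=0$ for $a>\deg L$.
* **(F2)** $\Phi^a(L)\cdot\Phi^{a'}(M)\subset\Phi^{a+a'}(L\otimes M)$.
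* **(F3)** If $\varphi:M^{1/q_0}\to L$ is $\mathcal O_X$-linear and $s\in\Phi^a(M)$, then $\varphi(s^{1/q_0})\in\Phi^{a/q_0}(L)$.

For the first part of (F1), take $V$ trivial. For the second, apply (S2) to $V\otimes\mathcal O_X\to L$. For (F2), take tensor products and use (S1).

For (F3), fix $q$. Choose $V\to M$, with $V$ on $K^{qq_0}$, witnessing $s\in\Phi^a_{qq_0}(M)$. Its transport $V^{1/q_0}$ is a bundle on $K^q$ with slopes at least $a/q_0$. The composite $V^{1/q_0}\to M^{1/q_0}\to L$ witnesses $\varphi(s^{1/q_0})\in\Phi_q^{a/q_0}(L)$.

**Proposition 4.1.** *If alternative (b) holds, then $\Phi^{1/2}(\mathcal O_X(AH))\ne0$ for some integer $A$.*

*Proof.* We first find $A$, depending only on $X$, $H$ and $b$, with the following property.

> For every $q_1$ and every effective divisor $G_1$ on $X_{K^{1/q_1}}$ with $\deg G_1\le b$, there is an $\mathcal O_X$-linear map $\psi:\mathcal O(G_1)\to\mathcal O_X(AH)$ with $\psi(1)\ne0$.

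Transport $G_1$ to a divisor $G'$ on $X$. Then $G'\cdot H^{n-1}\le q_1b$. In the embedding given by $H$, a prime divisor of degree $d$ lies on a hypersurface of degree $d$ not containing $X$, namely a suitable cone over it. So $q_1bH-G'$ is linearly equivalent to an effective divisor.

Choose $A_0$ such that $A_0H-K_X$ is linearly equivalent to an effective divisor. Choose $A_1>n$ such that $H^i(X,\omega_X(lH))=0$ for all $i>0$ and $l\ge A_1-n$. Put $A=A_0+A_1+b$. Duality for the Frobenius map gives
$$\mathcal Hom_{\mathcal O_X}\big(\mathcal O(G_1),\mathcal O_X(AH)\big)\cong\mathcal O_X\big((1-q_1)K_X-G'+q_1AH\big)^{1/q_1}.$$
The divisor on the right equals
$$K_X+q_1A_1H+q_1(A_0H-K_X)+(q_1bH-G').$$
So the $\mathcal Hom$ sheaf contains $\omega_X(q_1A_1H)^{1/q_1}$ as a subsheaf of the same rank. This subsheaf is $0$-regular with respect to $H$, hence globally generated. Global homomorphisms therefore span the $K$-dual of $K^{1/q_1}$, and one of them does not kill $1$. This proves the property.

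Now fix $q$, and take $D$ and $G$ as in (b). Let $V$ be the push-forward of $\mathcal O_{X_D}(G)$ to $K^q$. By the definition of cost,
$$\mu^-(V)\ge\deg G-\tfrac12\ge\tfrac12.$$
Choose $q_1$ with $D\subset K^{1/q_1}$, and let $G_1$ be the pull-back of $G$. The map $\psi$ restricts to an $\mathcal O_X^q$-linear map $V\to\mathcal O_X(AH)$. Hence $0\ne\psi(1)\in\Phi_q^{1/2}(\mathcal O_X(AH))$.

As $q$ grows, these spaces form a decreasing sequence of nonzero subspaces of the finite-dimensional space $H^0(X,AH)$. Their intersection is nonzero. ∎

The next proposition is where the Fano hypothesis enters.

**Proposition 4.2.** *If $(X,\Delta)$ is a strongly $F$-regular log Fano pair, then $\Phi^\varepsilon(M)=0$ for every line bundle $M$ and every $\varepsilon>0$.*

*Proof.* Suppose that $0\ne t\in\Phi^\varepsilon(M)$, and let $N$ be the divisor of $t$. Duality gives an isomorphism of $\mathcal O_X^{1/q_0}$-modules
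$$\mathcal Hom\big(\mathcal O_X(\lceil(q_0-1)\Delta\rceil+N)^{1/q_0},\mathcal O_X\big)\cong\mathcal O_X(J)^{1/q_0},$$
where $J=\lfloor-(q_0-1)(K_X+\Delta)\rfloor-N$.

Since $-(K_X+\Delta)$ is ample, $\mathcal O_X(J)$ is globally generated for $q_0\gg0$. To see this, apply Serre's theorem to each residue class of $q_0-1$ modulo the Cartier index. Fix such a $q_0$ for which the local splittings in the definition of strong $F$-regularity also exist.

Choose global generators of $\mathcal O_X(J)$, and restrict the corresponding maps to $\mathcal O_X(N)^{1/q_0}=M^{1/q_0}$. This gives $\varphi_1,\dots,\varphi_c:M^{1/q_0}\to\mathcal O_X$. Each local splitting is locally an $\mathcal O_X^{1/q_0}$-linear combination of the generators. Therefore the map of sheaves
$$(\mathcal O_X^{1/q_0})^{\oplus c}\to\mathcal O_X,\qquad (u_i^{1/q_0})_i\mapsto\sum_i\varphi_i\big((tu_i)^{1/q_0}\big)$$
is surjective.

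Tensor it with a sufficiently high power $L$ of $\mathcal O_X(H)$. By Serre vanishing, every $s\in H^0(X,L)$ can be written as
$$s=\sum_i\varphi_i\big((tu_i)^{1/q_0}\big),\qquad u_i\in H^0(X,L^{q_0}).\tag{4}$$
We may also assume that $H^0(X,L)^{\otimes q_0}\to H^0(X,L^{q_0})$ is surjective.

Put $a_*=\sup\{a:\Phi^a(L)=H^0(X,L)\}$. It is a real number by (F1). Let $a<a_*$. By (F2), every $tu_i$ in (4) lies in $\Phi^{q_0a+\varepsilon}(M\otimes L^{q_0})$. By (F3) and (4),
$$H^0(X,L)=\Phi^{a+\varepsilon/q_0}(L).$$
Letting $a$ tend to $a_*$ gives $a_*\ge a_*+\varepsilon/q_0$, a contradiction. ∎

*Proof of Theorem B(1).* We may replace $H$ by a very ample multiple. Propositions 4.1 and 4.2 exclude alternative (b) of Proposition 3.2. Take $Y=X_E$, with $E$ as in (a). ∎

## 5. Very free curves

For closely related results, see [JLR1]. We prove the version we need.

**Proposition 5.1.** *Let $Y$ be a normal projective variety of dimension $n\ge2$, and let $\nu:Y\to\mathbb P^n$ be finite. Let $V$ be a vector bundle on a big smooth open set $U\subset Y$, with $\mu^-(V)>0$ with respect to $\nu^*\mathcal O(1)$. Then there are $d_1,\dots,d_{n-1}\ge4$ such that, for a general complete intersection curve $B\subset\mathbb P^n$ of these degrees, $\nu^{-1}(B)\subset U$ and $V|_{\nu^{-1}(B)}$ is ample.*

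*Proof.* In this proof, $\mu_{\min}$ denotes the ordinary minimal Harder–Narasimhan slope.

**Step 1: passing to $\mathbb P^n$.** Put $W_e=\nu_*F^{e*}V$. It is a bundle on a big open subset of $\mathbb P^n$, and its rank $R$ is independent of $e$. Let $Q$ be its last Harder–Narasimhan quotient. Semistable sheaves on $\mathbb P^n$ are strongly semistable [MR], so $\nu^*Q$ is strongly semistable.

By finite duality, the inclusion $Q^\vee\subset W_e^\vee$ gives a nonzero map $\nu^*Q^\vee\to F^{e*}V^\vee\otimes\omega_{Y/\mathbb P^n}$. By (S2),
$$(\deg\nu)\,\mu_{\min}(W_e)\ge p^e\mu^-(V)-\deg\omega_{Y/\mathbb P^n}.$$
Fix $e$ such that $W=W_e$ has $\mu_{\min}(W)\ge R$.

By the Mehta–Ramanathan theorem [HL, Theorem 7.2.1], the Harder–Narasimhan factors of $W$ remain semistable on a general complete intersection curve of suitable large degrees $d_i$. Let $B_\eta$ be the generic such curve, and let $\delta=\prod d_i$. Then
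$$\mu_{\min}(W|_{B_\eta})\ge R\delta.\tag{5}$$

**Step 2: Frobenius on the generic curve.** We claim that every bundle $\mathcal G$ of rank at most $R$ on $B_\eta$ satisfies
$$\mu_{\min}(F^*\mathcal G)\ge p\,\mu_{\min}(\mathcal G)-(R-1)\delta.\tag{6}$$
We apply the usual canonical connection argument (compare [La, §2]) on the total space
$$\mathcal B=\{(x,g_1,\dots,g_{n-1}):g_i(x)=0\text{ for all }i\}\subset\mathbb P^n\times\prod_iH^0(\mathcal O(d_i)).$$

This is the total space of the vector bundle $\mathcal M=\bigoplus_i\ker\big(H^0(\mathcal O(d_i))\otimes\mathcal O\to\mathcal O(d_i)\big)$ on $\mathbb P^n$. So $\Omega_{\mathcal B}$ is an extension of the pull-backs of $\mathcal M^\vee$ and $\Omega_{\mathbb P^n}$. Both are subbundles of direct sums of copies of $\mathcal O(1)$. For $\mathcal M^\vee$, this holds because linear syzygies generate $\mathcal M(1)$.

To prove (6), we may assume that $\mathcal G$ is semistable. Let $P$ be a nonzero proper Harder–Narasimhan step of $F^*\mathcal G$. It does not descend to a subbundle of $\mathcal G$. By Cartier descent over $k(\mathcal B)$, its second fundamental form
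$$P\to(F^*\mathcal G/P)\otimes\Omega_{\mathcal B}|_{B_\eta}$$
is nonzero. Hence there is a nonzero map $P\to(F^*\mathcal G/P)(1)$. Consecutive Harder–Narasimhan slopes of $F^*\mathcal G$ therefore differ by at most $\delta$, which gives (6).

**Step 3: ampleness.** By (5), (6) and induction on $i$,
$$\mu_{\min}(F^{i*}W|_{B_\eta})\ge p^i\delta+(R-1)\delta.$$
For large $i$, Serre duality gives $H^1(B_\eta,(F^{i*}W)(-2))=0$. Then $(F^{i*}W)(-1)|_{B_\eta}$ is globally generated, so $W|_{B_\eta}$ is ample.

Ampleness is an open condition, so $W|_B$ is ample for general $B$. A general $B$ also avoids any given closed subset of codimension two. Since $\nu^*W\to F^{e*}V$ is surjective, $V|_{\nu^{-1}(B)}$ is ample. ∎

*Proof of Theorem B(2).* If $n=1$, then $X$ and $Y$ are projective lines. If $n\ge2$, compose $Y\to X$ with a finite linear projection defined by $H$, and apply Proposition 5.1 to $T_Y$.

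By Bertini's irreducibility theorem [Jo, Théorème 6.3], $\nu^{-1}(B)$ is irreducible for general $B$. The normalization $C$ of $\nu^{-1}(B)_{\rm red}$ is then a very free curve. ∎

In this construction $g(C)\ge g(B)\ge3$, because all $d_i\ge4$.

## 6. Fundamental groups

Let $f:C\to U$ be very free. After composing $f$ with a high power of the $k$-linear Frobenius, we may assume that
$$H^1\big(C,f^*T_U(-c_0-c_1)\big)=0\tag{7}$$
for two distinct points $c_0,c_1\in C$. This changes neither the genus nor the image of the fundamental group.

By deformation theory [Ko2, II.1.7], $f$ then extends, étale locally on the base, along any deformation of $C$. Moreover, the images of $c_0$ and $c_1$ can be moved independently.

**Proposition 6.1.** *Let $U$ be a smooth quasi-projective variety, and let $U\to Z$ be a morphism to a proper variety. If $f:C\to U$ is very free and $C$ has genus $g\ge3$, then $\pi_1(C)\to\pi_1(Z)$ is trivial.*

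*Proof.* Suppose not. Choose a finite étale Galois cover $\widetilde Z\to Z$ such that the image of $\pi_1(C)$ in its group contains an element $\tau$ of prime order $\ell$. Replace $Z$ by $\widetilde Z/\langle\tau\rangle$. Replace $U$ and $C$ by the corresponding pointed components of their pull-backs. The hypotheses are preserved, and now there is a class $\xi\in H^1(Z,\mathbb Z/\ell)$ whose pull-back to $C$ is nonzero. We may assume (7).

Let $\mathbb K$ be an algebraic closure of $k(M_g)$. Since $g\ge3$, there is a generic curve over $k(M_g)$. Let $\mathbf C$ be its base change to $\mathbb K$. Define
$$\Xi=\operatorname{span}\{u^*\xi : u:\mathbf C\to Z\text{ a }k\text{-morphism}\}\subset H^1(\mathbf C,\mathbb Z/\ell).$$
This subspace is stable under $\operatorname{Aut}(\mathbb K/k(M_g))$.

*The space $\Xi$ is nonzero.* By (7), $f$ extends to a family $\mathcal C\to S$ with $S$ connected and étale over the moduli stack of curves. The torsor on $\mathcal C$ defined by $\xi$ is smooth and proper over $S$. It has one connected geometric fibre, so its geometric generic fibre is connected. This gives a nonzero class in $\Xi$.

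*For every stable curve $C_0$ of genus $g$ over $k$, we have*
$$\dim\Xi\le\dim H^1(C_0,\mathbb Z/\ell).\tag{8}$$
Choose finitely many maps $u$ whose classes span $\Xi$. They are defined over a finite extension $\mathbb K_1$ of $k(M_g)$. Choose a discrete valuation ring $R\supset k$ with fraction field $\mathbb K_1$ and centre $[C_0]\in\overline M_g$.

After enlarging $\mathbb K_1$, the generic curve has a regular semistable model $\mathcal C_R$. Its geometric special fibre is obtained from $C_0$ by extending scalars and inserting chains of rational curves at the nodes. Since $Z$ is proper, each $u$ extends to the complement of finitely many closed points of $\mathcal C_R$. By Zariski–Nagata purity, $u^*\xi$ extends to all of $\mathcal C_R$.

Thus $\Xi$ lies in the image of $H^1(\mathcal C_{R^{\rm sh}},\mathbb Z/\ell)$. By proper base change, this group is isomorphic to $H^1(C_0,\mathbb Z/\ell)$. This proves (8).

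If $\ell=p$, take for $C_0$ a chain of $g$ supersingular elliptic curves. Then (8) gives $\Xi=0$, a contradiction.

If $\ell\ne p$, take $C_0$ irreducible with one node. Then $0<\dim\Xi\le2g-1$. By Deligne–Mumford [DM, 5.13–5.15], the geometric monodromy on $H^1(\mathbf C,\mathbb Z/\ell)$ is the full group $\operatorname{Sp}_{2g}(\mathbb F_\ell)$. This group acts irreducibly, which contradicts the stability of $\Xi$. ∎

### Proof of Theorem A

If $n\le1$, then $X$ is a point or $\mathbb P^1$. Assume $n\ge2$, and take $Y$ as in Theorem B.

**(1)** Let $U\subset Y$ be a big smooth open set on which the rational map $Y\dashrightarrow Z$ is defined. Let $\widetilde Z\to Z$ be a connected finite étale cover. It is irreducible because $Z$ is normal. Since $k(Y)/k(Z)$ is purely inseparable, $\widetilde U=U\times_Z\widetilde Z$ is also irreducible.

Construct a very free curve $C\to U$ from a general $B$, as in Section 5. Bertini's irreducibility theorem, applied to $\widetilde U\to\mathbb P^n$, shows that the preimage of $B$ in $\widetilde U$ is irreducible. So $C\times_Z\widetilde Z$ is connected. By Proposition 6.1, it is a trivial cover of $C$. Hence $\widetilde Z\to Z$ has degree one.

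**(2)** Choose a big smooth open set $U\subset Y$ lying over $X_{\rm reg}$. It is universally homeomorphic to a dense open subset of $X_{\rm reg}$, so $\pi_1(U)$ surjects onto $\pi_1(X_{\rm reg})$.

Take a very free curve $f:C\to U$ satisfying (7). Its deformations fixing $f(c_0)$ give a smooth connected variety $S$ and a map $C\times S\to U$. This map contracts $c_0\times S$ and is dominant on $c_1\times S$.

Since $C$ is proper, $\pi_1(C\times S)=\pi_1(C)\times\pi_1(S)$. The two slices therefore induce conjugate maps $\pi_1(S)\to\pi_1(U)$. The first is trivial. The second has image of finite index, because it comes from a dominant map of normal varieties. So $\pi_1(U)$ is finite.

**(3)** We use the degeneration argument of [JLR2]. By (7), the deformations of $(C,c_0,c_1,f)$ dominate $M_g\times U\times U$. Compose them with $Y\to X$. The space of two-pointed stable maps to $X$ of this genus and degree is proper [AO], so it surjects onto $\overline M_g\times X\times X$.

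Take a point of $\overline M_g$ representing a curve whose components are all rational. Every stable map over it has only rational components. Thus any two points of $X$ lie on a connected union of rational curves. ∎

### Proof of Corollary C

**(1)** The fibre over the vertex is $X$, up to nilpotents, and the resolution is an isomorphism elsewhere. By Theorem A and proper base change, every finite étale cover of the resolution is trivial over the henselization of the vertex. It therefore descends to the cone. The map on $\pi_1$ is also surjective, since the resolution is proper with connected fibres.

**(2)** Otherwise the quotient would be a smooth Fano variety with a nontrivial connected étale cover.

**(3)** The first assertion follows from Kummer theory. The second follows from the theorem of Esnault and Mehta [EM] that stratified bundles on a simply connected smooth projective variety are trivial. ∎
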